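\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{convention}{Convention}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lim}{Lim}
\newcommand{\R}{\mathbb R}
\newcommand{\hR}{\widehat{\mathbb R}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\bB}{\mathbb B}
\newcommand{\bH}{\mathbb H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\ez}{\varepsilon}

\begin{document}

\title[Riemann mapping and reflection theorems in space]
{Riemann mapping and Ahlfors reflection theorems in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge3$ other than four, we characterize the domains that are quasiconformally equivalent to a ball, and the quasisymmetric embeddings $\R^{n-1}\to\R^n$ that extend quasiconformally. We also characterize the $2$-spheres in $\hR^3$ that admit a quasiconformal, or a bilipschitz, reflection.
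\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{reflection} in a topological $(n-1)$-sphere $\Sigma\subset\hR^n=\R^n\cup\{\infty\}$ is a homeomorphism of $\hR^n$ that fixes each point of $\Sigma$ and exchanges the two complementary domains. In the plane, Ahlfors \cite{Ah} proved that a quasiconformal reflection exists if and only if a bilipschitz one does, and that both are equivalent to his three point condition. Koskela, Pankka and Zhang \cite{KPZ} asked for the corresponding condition for other classes of homeomorphisms, and found it for $p$-morphisms. Both constructions begin with the Riemann maps of the complementary domains. In space these maps are missing, and two problems arise already in the quasiconformal class:

\begin{quote}
\emph{Which domains in $\R^n$ are quasiconformal images of a ball? Which spheres in $\hR^3$ admit a quasiconformal reflection?}
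\end{quote}

The first one goes back to Gehring and V\"ais\"al\"a \cite{GV}. Our answers use the quasihyperbolic metric of a domain $D\subsetneq\R^n$,
\[
k_D(x,y)=\inf_\gamma\int_\gamma\frac{ds}{\delta_D},\qquad \delta_D(z)=\dist(z,\partial D),
\]
where $\gamma$ runs over the rectifiable curves from $x$ to $y$ in $D$. The domain is \emph{Gromov hyperbolic} if $(D,k_D)$ is. It is \emph{uniformly contractible} if for every $R$ there is $R'$ such that each $k_D$-ball of radius $R$ contracts in the concentric ball of radius $R'$. It is \emph{uniformly simply connected} if the same is required only of the loops in the smaller ball. In Euclidean terms, a contraction may neither travel much farther nor come much closer to the boundary than the set being contracted.

Our main result is the following mapping theorem.

\begin{thm}\label{thm:riemann}
Let $n\ge3$, $n\ne4$. A domain $D\subsetneq\R^n$ is quasiconformally equivalent to a ball if and only if
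\begin{enumerate}[(a)]
\item $D$ is Gromov hyperbolic,
\item its Gromov boundary is quasisymmetrically equivalent to $\bS^{n-1}$, and
\item $D$ is uniformly contractible.
\end{enumerate}
For $n=3$, condition (c) may be replaced by uniform simple connectivity.
\end{thm}

The necessity of these conditions is standard; the point is that they suffice. Condition (a) has a Euclidean description \cite{BHK,BB}, and for $n=3$ condition (b) has an intrinsic description due to Bonk and Kleiner \cite{BK}. For $n\ge5$ the theorem reduces the mapping problem to the recognition of quasisymmetric spheres, which we do not address.

The same construction solves the reflection problem. Recall that $D$ is \emph{uniform} if there is $C$ such that any $x,y\in D$ are joined by a curve of length at most $C|x-y|$, each point $z$ of which is within arc length $C\delta_D(z)$ of an end point. After a rotation of $\hR^3$ we may assume that our sphere passes through $\infty$.

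\begin{thm}\label{thm:reflection}
Let $\Sigma\subset\hR^3$ be a topological $2$-sphere with $\infty\in\Sigma$. The following are equivalent:
\begin{enumerate}
\item $\Sigma$ admits a quasiconformal reflection.
\item $\Sigma$ admits a bilipschitz reflection.
\item Both complementary domains of $\Sigma$ are uniform and uniformly simply connected.
\end{enumerate}
\end{thm}

Theorem \ref{thm:reflection} is not a consequence of Theorem \ref{thm:riemann}. The product of an unbounded snowflake curve and a line admits a bilipschitz reflection, but it is not a quasisymmetric plane \cite{T2}. Both theorems come from Theorem \ref{thm:main}, which replaces a quasi-isometry between two domains by a bilipschitz homeomorphism.

\subsection*{Comparison to earlier results}
Gehring's mapping theorem \cite{Ge} assumes that a quasiconformal map is already given near the boundary. The extension theorem of Tukia and V\"ais\"al\"a \cite{TV2} starts from a boundary map, but both domains are half-spaces. Uniformity conditions for loops and spheres were introduced by Alestalo \cite{Al} and by Heinonen and Yang \cite{HY}. The topological model for our results is the flatness criterion of Bing \cite{Bi}, extended to high dimensions by \v Cernavski\u\i\ and Daverman \cite{Da}. For $n\ge5$, bounded rigidity theorems such as \cite{GTY} replace quasi-isometries by homeomorphisms, but with no control on small scales; see \cite{At} for surgery with bounded geometry.

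In Theorem \ref{thm:reflection}, the equivalence of (1) and (2) is a known consequence of \cite{TV1}, and uniformity in (3) is necessary by \cite{HY}. The necessity of the remaining condition is a scale invariant form of the tameness asked about in \cite[Question 26]{HS}; for that question see \cite{OP,Gr,FS}. For $n=3$, characterizations of a similar kind to ours were announced by Hamilton \cite{Ha}. To our knowledge those proofs have not been confirmed, and the survey \cite{DPT} reports only a partial solution of the tameness question. We use nothing from \cite{Ha}.

\subsection*{Idea of the proof}
By the work of Sullivan \cite{Su} and Tukia and V\"ais\"al\"a \cite{TV1}, it is enough to find a homeomorphism that is uniformly continuous, together with its inverse, in the quasihyperbolic metrics. Controlled topology gives a homeomorphism, but no modulus of continuity. We recover a modulus by a compactness argument, applied to all views of the domain from its own points. This gives a collar of the boundary at each location and scale. These collars are unrelated to each other. We use them to push the boundary inwards again and again, in such a way that each point is moved only a bounded number of times. The result is a single collar that is controlled at every scale.

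The necessity of (3) needs a separate, three-dimensional argument. We fold randomly translated spheres into one complementary domain, and then cut and paste them until one of them stays away from $\Sigma$.

\subsection*{Application: the Schoenflies problem}
Bilipschitz embeddings of a plane in $\R^3$ can be wild; see \cite{T1}. The next theorem identifies the only obstruction to extending such an embedding.

\begin{thm}\label{thm:schoenflies}
Let $n\ge3$, $n\ne4$. A quasisymmetric embedding $f\colon\R^{n-1}\to\R^n$ extends to a quasiconformal homeomorphism of $\R^n$ if and only if both complementary domains of its image are uniformly simply connected. If in addition $f$ is bilipschitz, then the extension can be taken to be bilipschitz.
\end{thm}

A \emph{quasisphere} is the image of a round sphere under a quasiconformal homeomorphism of $\hR^3$. Ahlfors' description of quasicircles takes the following form in space.

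\begin{cor}\label{cor:quasisphere}
A topological $2$-sphere in $\hR^3$ is a quasisphere if and only if it admits a quasiconformal reflection and is quasisymmetrically equivalent to $\bS^2$. For Ahlfors $2$-regular spheres the second condition may be omitted.
\end{cor}

Our proofs use compactness and give no explicit distortion bounds. They leave open the case $n=4$, where Sullivan's approximation theorem is not available, and the analogue of Theorem \ref{thm:reflection} for $n\ge4$.

\section*{Notation and terminology}

We write $\bB^n$ for the closed unit ball and $\bH^n$ for the upper half-space, whose quasihyperbolic metric is the hyperbolic metric. The space $\hR^n$ carries the chordal metric. Quasiconformal maps may reverse orientation. Quasi-isometries are always coarsely surjective. The symbols $\lesssim$ and $\sim$ denote inequalities up to multiplicative constants.

A family of embeddings between metric spaces is \emph{uniform} if the embeddings and their inverses have a common modulus of continuity. Suppose that a number $r>0$ is attached to each embedding. The family is \emph{uniform at scale $r$} if it becomes uniform when the metrics of the source and the target are divided by $r$. Compositions of boundedly many maps from uniform families again form a uniform family.

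\section{Preliminaries}

\subsection{Solid maps}
A homeomorphism between domains is \emph{solid} if it and its inverse are uniformly continuous in the quasihyperbolic metrics. These metrics are proper and geodesic. Hence a solid homeomorphism is a quasi-isometry, and it preserves uniform contractibility and uniform simple connectivity. Quasiconformal homeomorphisms are solid \cite{GO}. The following converse rests on \cite{Su}.

\begin{thm}[{\cite[Section 7]{TV1}}]\label{thm:TV}
Let $n\ne4$ and let $f\colon D\to D'$ be a solid homeomorphism between proper subdomains of $\R^n$. There is a homeomorphism $F\colon D\to D'$, bilipschitz in the quasihyperbolic metrics, with $k_{D'}(F(x),f(x))\le1$ for all $x\in D$.
\end{thm}

Near $x$, such a map $F$ stretches all Euclidean lengths by a factor comparable to $\delta_{D'}(F(x))/\delta_D(x)$. In particular, it is quasiconformal.

\subsection{Limit domains}
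The \emph{normalized copy} of $D$ at $x\in D$ is $D_x=(D-x)/\delta_D(x)$. Let $G_i$ be domains with $0\in G_i$ and $\delta_{G_i}(0)=1$. Along a subsequence, their complements converge in the Hausdorff metric of $\hR^n$ to a closed set. If $G$ is the complementary component of this set that contains $0$, we write $G_i\to G$; this is kernel convergence. Every compact subset of $G$ then lies in $G_i$ for large $i$. The $k_{G_i}$-ball of radius $R$ about $0$ is connected and lies in $\{|x|\le e^R,\ \delta_{G_i}(x)\ge e^{-R}\}$, so for large $i$ it lies in a fixed compact subset of $G$. Consequently $k_{G_i}\to k_G$ locally uniformly.

Let $\Lim(D)$ be the set of limits of normalized copies of $D$. By a diagonal argument, it is closed under kernel convergence.

\begin{lem}\label{lem:limits}
A domain $D$ is uniformly contractible if and only if every $G\in\Lim(D)$ is contractible. In this case these domains are uniformly contractible with a common function $R\mapsto R'$. The same statements hold for simple connectivity.
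\end{lem}

\begin{proof}
If $D_{x_i}\to G$, then a contraction that takes place in a ball of fixed radius in $D_{x_i}$ takes place in a slightly larger ball of $G$, once $i$ is large. This proves one implication and the second assertion. Conversely, suppose that the ball of radius $R$ about $0$ in $D_{x_i}$ does not contract in the ball of radius $i$, and pass to a limit $G$. The smaller balls eventually lie in one compact connected polyhedron in $G$. If $G$ is contractible, this polyhedron contracts in a compact subset of $G$, which is a contradiction. For loops, use that its fundamental group is finitely generated.
\end{proof}

\subsection{Gromov boundaries}
Write $k=k_D$ and
\[
(x|y)_o=\tfrac12\big(k(x,o)+k(y,o)-k(x,y)\big).
\]
Hyperbolicity means that $(x|y)_o\ge\min\{(x|z)_o,(z|y)_o\}-C$ for all quadruples. It passes to $\Lim(D)$ with the same constant. The Gromov product extends to the compactification $D^*=D\cup\partial^*D$, where its properties hold up to additive constants. We set $k(x,y)=\infty$ if $x\ne y$ and one of these points is in $\partial^*D$. We use the following standard facts.

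\begin{enumerate}[(G1)]
\item For a sufficiently small $\ez>0$ and every $o\in D$ there is a metric $d_o$ on $D^*$ with
\[
d_o(x,y)\sim v_o(x,y):=e^{-\ez(x|y)_o}\min\{1,k(x,y)\},
\]
with constants independent of $o$. The space $(D^*,d_o)$ is compact and is the completion of $(D,d_o)$ \cite[Chapter 4]{BHK}.
\item A quasi-isometry $q\colon D\to D'$ preserves hyperbolicity and satisfies $1+(qx|qy)_{q(o)}\sim1+(x|y)_o$. It induces a quasisymmetric boundary homeomorphism, and the maps $(\partial^*D,d_o)\to(\partial^*D',d_{q(o)})$, $o\in D$, form a uniform family \cite[Sections 5--6]{BS}.
\item A quasisymmetric homeomorphism between nondegenerate connected Gromov boundaries of two hyperbolic domains is induced by a quasi-isometry. This follows from \cite[Theorems 7.4 and 8.2]{BS}, since hyperbolic domains are roughly starlike \cite[Chapter 7]{BHK}.
\item A uniform domain $D$ is hyperbolic, $D^*$ is its closure in $\hR^n$, and on the boundary $d_o$ is quasisymmetrically equivalent to the chordal metric. The natural maps from $(\partial^*D,d_o)$ onto the boundary of $D_o$ in $\hR^n$ form a uniform family. See \cite[Chapter 3]{BHK}, applied to $D_o$ with the spherical metric.
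\end{enumerate}

\subsection{Controlled topology}
Let $\beta$ be an open cover of a manifold $N$. A proper map $f\colon M\to N$ is a \emph{$\beta$-equivalence} if there are $g\colon N\to M$ and homotopies $fg\simeq\mathrm{id}$ and $gf\simeq\mathrm{id}$ such that each track of the first, and the $f$-image of each track of the second, lies in a member of $\beta$.

\begin{thm}[\cite{CF,J1,J2}]\label{thm:alpha}
Let $N$ be a topological manifold of dimension $m\ge2$, $m\ne4$, possibly with boundary. For every open cover $\alpha$ of $N$ there is an open cover $\beta$ with the following property. Every $\beta$-equivalence from an $m$-manifold $M$ to $N$ that maps $\partial M$ homeomorphically onto $\partial N$ is $\alpha$-close to a homeomorphism.
\end{thm}

For $m=3$, \cite{J2} assumes that $M$ contains no fake cells. This is automatic below, since our $3$-manifolds embed in $\R^3$.

\begin{lem}[{\cite[Proposition 2.1]{BM}}]\label{lem:BM}
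Let $X$ be a compact metric space of dimension $n$, and $Z$ a closed nowhere dense subset such that $X\setminus Z$ is an ANR. Suppose that every neighborhood $O$ of a point of $Z$ contains a neighborhood $O'$ such that all maps $\bS^j\to O'\setminus Z$, $0\le j\le n$, contract in $O\setminus Z$. Then $X$ is an ANR, and there is a homotopy $h_t\colon X\to X$ with $h_0=\mathrm{id}$ and $h_t(X)\cap Z=\emptyset$ for $t>0$.
\end{lem}

\section{Construction of the homeomorphism: the idea}

\begin{defn}
A Gromov hyperbolic domain $D\subsetneq\R^n$ has \emph{uniformly spherical boundary} if there is a uniform family of homeomorphisms $\bS^{n-1}\to(\partial^*D,d_o)$, $o\in D$.
\end{defn}

The half-space has this property, since its isometries act transitively. By (G2), the property is invariant under quasi-isometries. No relation between the homeomorphisms for different points $o$ is required, and this will allow boundaries that are not quasisymmetric spheres.

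\begin{thm}\label{thm:main}
Let $n\ge3$, $n\ne4$, and let $D,D'\subsetneq\R^n$ be uniformly contractible Gromov hyperbolic domains. Suppose that $D$ has uniformly spherical boundary. Then every quasi-isometry $q\colon D\to D'$ has the same boundary map as some homeomorphism $F\colon D\to D'$ that is bilipschitz in the quasihyperbolic metrics.
\end{thm}

The proof has four steps.

\emph{Step 1:} The space $D^*$ is a closed ball, and so is every limit of the spaces $(D^*,d_o)$.

\emph{Step 2:} These balls have a uniform family of parametrizations.

\emph{Step 3:} The parametrizations give local collars of the boundary at all scales. We measure the scales of both domains in $D$.

\emph{Step 4:} The local collars combine into one collar that is controlled at every scale.

Matching the collars of $D$ and $D'$ then proves the theorem.

\begin{convention}
In Sections \ref{sec:step1}--\ref{sec:main} the data of Theorem \ref{thm:main} are fixed. Constants may depend on these data, but not on base points or scales. Steps 1 and 2 are written for $D$ and apply equally to $D'$.
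\end{convention}

\section{Step 1: The compactifications are balls}\label{sec:step1}

We first observe that, in the metric $d_o$,
\begin{equation}\label{eq:visible}
\dist(x,\partial^*D)\sim e^{-\ez k(o,x)}\qquad\text{for all }o,x\in D.
\end{equation}
The lower bound holds because $(x|\xi)_o\le k(o,x)$. For the upper bound, note that the $d_x$-diameter of $\partial^*D$ is bounded from below, so $(\xi|\eta)_x\le C$ for some $\xi,\eta\in\partial^*D$. By hyperbolicity one of these points, say $\xi$, satisfies $(o|\xi)_x\le C'$. Then $(x|\xi)_o\ge k(o,x)-C''$.

Given a constant $A$ and a continuous modulus of continuity $\omega$, let $\cK$ be the class of completions $X$ of spaces $(G,d)$ with the following properties, where $Z=X\setminus G$:
\begin{enumerate}[(K1)]
\item $G\in\Lim(D)$, and $d$ is a metric on $G$ with $A^{-1}v_0\le d\le Av_0$.
\item $\dist(x,Z)\le Ae^{-\ez k_G(0,x)}$ for all $x\in G$.
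\item There is a homeomorphism $b\colon\bS^{n-1}\to Z$ such that $b$ and $b^{-1}$ have modulus of continuity $\omega$.
\end{enumerate}
Here $v_0$ is computed in $G$. We fix $A$ and $\omega$ so that $\cK$ contains $(D^*,d_o)$, up to isometry, for every $o\in D$.

\begin{lem}\label{lem:filling}
For every $\eta>0$ there is $\eta'>0$ such that, for all $X\in\cK$ and $0\le j\le n$, each map $\varphi\colon\bS^j\to G$ of $d$-diameter less than $\eta'$ extends to a map $\bB^{j+1}\to G$ of $d$-diameter less than $\eta$.
\end{lem}

\begin{proof}
Let $a$ be a point in the image of $\varphi$. We first construct an extension that stays within a fixed quasihyperbolic distance $R_0$ of geodesics from $a$ to the image of $\varphi$. Triangulate $\bS^j$ so that the images of the simplices have $k_G$-diameter at most $1$. For a vertex $u$, let $\gamma_u$ be a unit speed geodesic from $a$ to $\varphi(u)$, continued as a constant. By hyperbolicity, $k_G(\gamma_u(t),\gamma_{u'}(t))\le C$ for adjacent vertices and all $t$.

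Take an integer $m$ larger than the lengths of these geodesics, and give $\bS^j\times[0,m]$ the product cell structure with unit intervals. Map the bottom to $a$, the top by $\varphi$, and each vertex $(u,l)$ to $\gamma_u(l)$. By Lemma \ref{lem:limits} we can extend over the cells, in increasing dimension, so that their images have bounded $k_G$-diameter. This is the required extension.

Choose $R$ with $2Ae^{-\ez(R-1-R_0)}<\eta$, and let $\eta'\le A^{-1}e^{-\ez R}$. Suppose that $k_G(0,a)\ge R$. By (K1), every $x$ in the image of $\varphi$ satisfies $(a|x)_0\ge R-1$. The triangle inequality gives $(a|z)_0\ge(a|x)_0$ for $z$ on a geodesic from $a$ to $x$. Hence $(a|y)_0\ge R-1-R_0$ for all points $y$ of our extension, whose $d$-diameter is therefore less than $\eta$.

If $k_G(0,a)<R$, then $A^{-1}e^{-\ez R}\min\{1,k_G(a,\cdot)\}\le d(a,\cdot)\le Ak_G(a,\cdot)$. For sufficiently small $\eta'$, the Euclidean cone over $\varphi$ with vertex $a$ is then a suitable extension.
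\end{proof}

The next lemma is a form of the \v Cernavski\u\i--Seebeck theorem; compare \cite{Fe}.

\begin{lem}\label{lem:ball}
For every $X\in\cK$, the pair $(X,Z)$ is homeomorphic to $(\bB^n,\bS^{n-1})$.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:filling} and \ref{lem:BM}, $X$ is an ANR and admits a homotopy $h_t$ that pushes it off $Z$. Since $G$ is contractible, $X$ is an absolute retract.

Extend $b^{-1}$ to a map $f\colon X\to\bB^n$ that takes $G$ into the open ball $N$. Extend $b$ to a map $g\colon\bB^n\to X$ with $g(N)\subset G$; the last condition is achieved by applying $h_t$ with $t=1-|y|$. In the same way we find a homotopy $gf\simeq\mathrm{id}$ that fixes $Z$ and keeps $G$ in $G$. Join $fg$ to the identity by the straight line homotopy. By a \emph{track} we mean the track of a point of $N$ under the latter homotopy, or the $f$-image of the track of a point of $G$ under the former. Tracks are compact subsets of $N$. By compactness, a track that comes sufficiently close to $\bS^{n-1}$ has arbitrarily small diameter.

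Let $\alpha$ be the cover of $N$ by the balls $B(y,(1-|y|)/2)$, and let $\beta$ be given by Theorem \ref{thm:alpha}. Choose $0<s_1<s_2<\dots\to1$ and $\eta_j>0$ so that each of the following sets lies in a member of $\beta$: the ball $\{|y|\le s_2\}$, and every subset of $\{s_j\le|y|\le s_{j+2}\}$ whose radial projection has diameter less than $\eta_j$. Then choose $0<r_1<r_2<\dots\to1$ so that every track that leaves $\{|y|\le r_{j+1}\}$ lies in $\{|y|\ge r_j\}$ and has radial projection of diameter less than $\eta_j$.

Let $\theta$ be a radial homeomorphism of $\bB^n$ that takes the radius $r_j$ to $s_j$ for all $j$. It maps each track into a member of $\beta$. Thus $\theta f\colon G\to N$ is a $\beta$-equivalence, with homotopy inverse $g\theta^{-1}$. It is $\alpha$-close to a homeomorphism, which extends continuously by $b^{-1}$ to $Z$. The extension is a continuous bijection between compact spaces.
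\end{proof}

\section{Step 2: Uniform parametrizations}

A family of metric spaces is \emph{equi-$LC^m$} if for every $\eta>0$ there is $\eta'>0$ such that, in each of the spaces, all maps of $\bS^j$, $0\le j\le m$, of diameter less than $\eta'$ contract in sets of diameter less than $\eta$. The first paragraph of the next proof is the stability argument of \cite{GPW}. The last one is the classical proof that an open map on a complete space is compact-covering.

\begin{lem}\label{lem:param}
Let $M$ be $\bS^2$, or $\bB^m$ with $m\ge3$, $m\ne4$. Let $\mathcal F$ be an equi-$LC^{\dim M}$ family of metric spaces homeomorphic to $M$. Suppose that every sequence in $\mathcal F$ has a subsequence $X_i$ for which there are $X\in\mathcal F$ and Gromov--Hausdorff approximations $u_i\colon X_i\to X$, with errors tending to zero, that map $\partial X_i$ homeomorphically onto $\partial X$. Then there is a uniform family of homeomorphisms $M\to X$, $X\in\mathcal F$.
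\end{lem}

\begin{proof}
We first replace the maps $u_i$, which need not be continuous, by homeomorphisms. Triangulate $X_i$ with mesh tending to zero. Keep $u_i$ on the boundary and on the vertices, and extend over the other simplices by the equi-$LC$ property. We obtain continuous maps $f_i$ at distance $o(1)$ from $u_i$, and we may assume that they take interior to interior. Approximate inverses give in the same way maps $g_i\colon X\to X_i$ that equal $f_i^{-1}$ on the boundary. Both $f_ig_i$ and $g_if_i$ are at distance $o(1)$ from the identity. Extending cell by cell again, we join them to the identity, relative to the boundary, by homotopies with tracks of diameter $o(1)$. By Theorem \ref{thm:alpha} for the fixed manifold $X$, there are homeomorphisms $X_i\to X$ at distance $o(1)$ from $f_i$. They change distances by $o(1)$.

We identify isometric spaces, so that $\mathcal F$ is compact in the Gromov--Hausdorff metric. Let $\cM$ be the set of continuous metrics $d$ on $M$ with $(M,d)\in\mathcal F$, under uniform convergence, and let $\pi\colon\cM\to\mathcal F$ be the natural continuous surjection. The continuous metrics form a $G_\delta$-subset of $C(M\times M)$, and $\cM$ is closed in this subset. So we may fix a complete metric on $\cM$. The map $\pi$ is open. Indeed, if $X_i\to\pi(d)$, then along a subsequence the homeomorphisms just constructed turn the metrics of $X_i$ into elements of $\cM$ that converge to $d$.

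Since $\pi$ is open and $\mathcal F$ is compact, we can choose finite sets $E_j\subset\cM$ successively so that the open $2^{-j}$-neighborhood of $E_j$ projects onto $\mathcal F$ and contains $E_{j+1}$. The closure $E$ of $\bigcup_jE_j$ is totally bounded, hence compact. Every fiber of $\pi$ is closed and has distance zero from $E$, so $\pi(E)=\mathcal F$. By compactness, the metrics in $E$ are equicontinuous, and they have a common positive lower bound outside any neighborhood of the diagonal. Hence the identity maps $M\to(M,d)$, $d\in E$, form a uniform family.
\end{proof}

\begin{prop}\label{prop:param}
There is a uniform family of homeomorphisms $\bB^n\to(D^*,d_o)$, $o\in D$.
\end{prop}

\begin{proof}
We apply Lemma \ref{lem:param} to $\cK$. Its members are balls by Lemma \ref{lem:ball}. Since spheres can be pushed slightly into the interior, $\cK$ is equi-$LC^n$ by Lemma \ref{lem:filling}.

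Consider a sequence $X_i\in\cK$, with data $G_i,d_i,Z_i,b_i$. Along a subsequence $G_i\to G\in\Lim(D)$. Since $d_i\le Ak_{G_i}$, we may also assume that $d_i$ converges locally uniformly to a metric $d$ on $G$, and $d$ satisfies (K1). Let $X=G\cup Z$ be its completion. The quasihyperbolic ball of radius $R$ about $0$ is $Ae^{-\ez R}$-dense in each of the spaces $X_i$ and $X$. Hence there are approximations $u_i\colon X_i\to X$, with errors tending to zero, that eventually equal the identity on each compact subset of $G$.

By the Arzel\`a--Ascoli theorem we may assume that $u_ib_i$ converges uniformly to an embedding $b$ such that $b$ and $b^{-1}$ have modulus $\omega$. For $x\in G$, the bounds
\[
A^{-1}e^{-\ez k_{G_i}(0,x)}\le\dist(x,Z_i)\le Ae^{-\ez k_{G_i}(0,x)}
\]
pass to the limit, with $b(\bS^{n-1})$ in place of $Z_i$. They show that $b(\bS^{n-1})=Z$. Thus $X\in\cK$. Finally, redefine $u_i$ on $Z_i$ to be $bb_i^{-1}$.
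\end{proof}

\section{Step 3: Local collars}

Let $\Omega$ be either $D$ or $D'$, and write $X=\Omega^*$ and $Z=\partial^*\Omega$. Let $p\colon\Omega\to D$ be the identity in the first case and a quasi-inverse of $q$ in the second, extended to $Z$ by its boundary map. For $o\in D$ put
\[
w_o(x,y)=e^{-\ez(px|py)_o}\min\{1,k_\Omega(x,y)\},\qquad x,y\in X.
\]
Each $o$ is at bounded distance from some $p(o')$. By (G2), $w_o$ is small if and only if the metric $d_{o'}$ of $X$ is small, uniformly in $o$. Proposition \ref{prop:param} therefore gives homeomorphisms $H_o\colon\bB^n\to X$ that are uniform with respect to $w_o$.

We have $w_o(x,y)\lesssim w_o(x,z)+w_o(z,y)$. If $k_\Omega(x,z)$ and $k_\Omega(z,y)$ are both at least $1$, this is hyperbolicity. Otherwise it holds because moving a point by at most $1$ changes the Gromov products by a bounded amount. Fix $o_*\in D$. By \cite[Proposition 14.5]{He}, for a sufficiently small $a>0$ there is a metric
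\[
\rho\sim w_{o_*}^a
\]
on $X$. We use the same $a$ for both domains. Then \emph{the boundary map of $q$ is bilipschitz in the metrics $\rho$.} From now on, distances in $X$ refer to $\rho$.

By \eqref{eq:visible}, $\dist(x,Z)\sim e^{-a\ez k_D(o_*,px)}$ for $x\in\Omega$. Hence $\rho(x,y)/\dist(x,Z)\gtrsim\min\{1,k_\Omega(x,y)\}^a$, and the two sides are comparable when $k_\Omega(x,y)\le1$. Thus, for sequences in $\Omega$,
\begin{equation}\label{eq:whitney}
k_\Omega(x_i,y_i)\to0\quad\Longleftrightarrow\quad\frac{\rho(x_i,y_i)}{\dist(x_i,Z)}\to0.
\end{equation}
Let $Z(\xi,r)$ denote the closed ball in $Z$ with center $\xi$ and radius $r$.

\begin{lem}\label{lem:local}
The space $Z$ is doubling. There are $\kappa>0$ and embeddings
\[
c=c_{\xi,r}\colon Z(\xi,r)\times[0,r]\to X,\qquad \xi\in Z,\quad 0<r\le1,
\]
uniform at scale $r$, such that $c(\eta,0)=\eta$ and $c(\eta,s)\in\Omega$ for $s>0$. The image of $c$ has diameter at most $Cr$ and contains the $\kappa r$-neighborhood of $c(Z(\xi,r/2)\times[0,r/2])$.
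\end{lem}

\begin{proof}
Write $r=e^{-a\ez t}$. Let $o$ be the point at distance $t$ from $o_*$ on a geodesic ray from $o_*$ to $p(\xi)$, and put $\mu(x)=(px|o_*)_o\ge0$. Expanding the Gromov products gives, up to a bounded error,
\begin{equation}\label{eq:base}
(px|py)_o=(px|py)_{o_*}-t+\mu(x)+\mu(y).
\end{equation}
If $\eta\in Z(\xi,r)$, then $(p\eta|p\xi)_{o_*}\ge t-C$. Hence $(p\eta|o)_{o_*}\ge t-C'$, which means that $\mu(\eta)$ is bounded. Moreover,
\[
\mu(\eta)\ge\min\{\mu(y),(py|p\eta)_o\}-C\qquad\text{for all }y\in X.
\]
So, for a sufficiently small constant $\kappa_0$, the function $\mu$ is bounded on
\[
Y=\{y\in X:\ w_o(y,\eta)\le\kappa_0\text{ for some }\eta\in Z(\xi,r)\}.
\]
It now follows from \eqref{eq:base} that
\begin{equation}\label{eq:compare}
w_o^a\lesssim\rho/r\ \text{ on }X,\qquad w_o^a\sim\rho/r\ \text{ on }Y.
\end{equation}
In particular, $H_o^{-1}$ embeds $(Z(\xi,r),\rho/r)$ uniformly into $\bS^{n-1}$. This proves that $Z$ is doubling.

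Define
\[
c(\eta,s)=H_o\big((1-\tau s/r)H_o^{-1}(\eta)\big),
\]
where the constant $\tau\in(0,1/2)$ is so small that the image lies in $Y$. By \eqref{eq:compare}, these embeddings are uniform at scale $r$ and their images have diameter at most $Cr$.

Let $x=c(\eta,s)$ with $\eta\in Z(\xi,r/2)$ and $s\le r/2$, and let $\rho(x,y)<\kappa r$. By \eqref{eq:compare}, $H_o^{-1}(y)$ is as close to $H_o^{-1}(x)$ as we wish if $\kappa$ is small. Then $y=H_o((1-\tau s'/r)H_o^{-1}(\zeta))$, where $0\le s'\le r$, $\zeta\in Z$, and $w_o(\zeta,\eta)$ is as small as we wish. Thus $\zeta\in Y$ and $\rho(\zeta,\eta)\le r/2$, so $y$ is in the image of $c$.
\end{proof}

\section{Step 4: One collar for all scales}

Attach an external collar to $X$ by setting
\[
X^+=(X\times\{0\})\cup(Z\times(-\infty,0]),
\]
with the sum metric. We identify $X$ with $X\times\{0\}$. At a single scale we use Connelly's proof \cite{Co} of the collaring theorem, keeping track of the moduli of continuity.

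\begin{lem}\label{lem:push}
There are $0<c_0<C_0$ and homeomorphisms $P_r$ of $X^+$, $0<r\le1$, uniform at scale $r$, such that
\begin{enumerate}[(i)]
\item $P_r(\eta,s)=(\eta,s+r/4)$ for $s\le-r/4$;
\item $P_r$ moves points by at most $C_0r$, and fixes each $x\in X$ with $\dist(x,Z)\ge C_0r$;
\item $P_r(X)\subset X$ and $\dist(P_r(X),Z)\ge c_0r$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\{\xi_l\}$ be a maximal $r/4$-separated set in $Z$. Since $Z$ is doubling, there is a partition of unity by $C/r$-Lipschitz functions $\phi_l$ supported in $Z(\xi_l,r/2)$. Extend $c_l=c_{\xi_l,r}$ by the identity to $Z(\xi_l,r)\times(-\infty,r]$. These embeddings into $X^+$ are still uniform at scale $r$. The image of $c_l$ contains the $\kappa r$-neighborhood of
\[
S_l=c_l\big(Z(\xi_l,r/2)\times(-\infty,r/2]\big).
\]

For $0\le u\le1$, let $\tau_u(s)$ be equal to $s+ur/4$ for $s\le0$, equal to $s$ for $s\ge r/2$, and affine in between. Define
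\[
Q_l(c_l(\eta,s))=c_l\big(\eta,\tau_{\phi_l(\eta)}(s)\big),
\]
and let $Q_l$ be the identity elsewhere. It is a bijection supported in $S_l$, and it is bilipschitz with a fixed constant in the coordinates $c_l$. Two points at distance less than $\kappa r$ either both lie in the image of $c_l$ or both lie outside $S_l$. Hence the maps $Q_l$ are uniform at scale $r$. They move points by at most $Cr$.

By doubling, the indices split into boundedly many classes, in each of which the sets $S_l$ are at mutual distance at least $r$. The composition of the maps in one class is again uniform at scale $r$. Let $P_r$ be the composition of all $Q_l$, taken class by class. It is uniform at scale $r$ and satisfies (ii). Property (i) holds because $\sum_l\phi_l=1$, and it implies that $P_r(X)\subset X$. Finally, $X$ is at distance $r/4$ from $Z\times\{-r/4\}=P_r^{-1}(Z)$. The uniform continuity of $P_r^{-1}$ gives (iii).
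\end{proof}

\begin{prop}\label{prop:collar}
Let $0<\lambda<c_0/C_0$. There is an embedding $\Psi\colon Z\times[1,\infty]\to X$ with $\Psi(\eta,\infty)=\eta$, such that the closure of the complement of its image is an $n$-ball with boundary $\Psi(Z\times\{1\})$. For sequences in $Z\times[1,\infty)$,
\begin{equation}\label{eq:solid}
k_\Omega\big(\Psi(\eta_i,s_i),\Psi(\zeta_i,t_i)\big)\to0
\ \Longleftrightarrow\
|s_i-t_i|+\lambda^{-s_i}\rho(\eta_i,\zeta_i)\to0.
\end{equation}
\end{prop}

\begin{proof}
For $j\ge1$, put $r_j=\lambda^j$ and write $P_j$ for $P_{r_j}$. Let
\[
B_j=P_j(X),\qquad A_j=P_j(Z\times[-r_j/4,0]).
\]
By (i), $X=A_j\cup B_j$ and $A_j\cap B_j=P_j(Z)$. By (ii), (iii) and the choice of $\lambda$, the map $P_{j+1}$ is the identity on $B_j$. Therefore
\[
B_{j+1}=P_{j+1}(A_j)\cup B_j,\qquad P_{j+1}(A_j)\cap B_j=P_j(Z).
\]
By (ii), the balls $B_j$ exhaust $\Omega$. Define
\[
\Psi(\eta,j+s)=P_{j+1}P_j(\eta,-sr_j/4),\qquad 0\le s\le1.
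\]
This equals $P_j(\eta)$ for $s=0$ and $P_{j+1}(\eta)$ for $s=1$. So the pieces fit together to a continuous bijection from $Z\times[1,\infty)$ onto the complement of the interior of $B_1$ in $\Omega$. With constants that now depend on $\lambda$,
\begin{equation}\label{eq:depth}
\rho(\Psi(\eta,t),\eta)\sim\dist(\Psi(\eta,t),Z)\sim\lambda^t.
\end{equation}
Hence $\Psi$ extends to the required embedding.

Fix an integer $m\ge1$. For $j\le t\le j+m$ we have the single formula
\[
\Psi(\eta,t)=P_{j+m}\cdots P_{j+1}P_j(\eta,-\ell(t)),
\]
where $\ell(j)=0$ and $\ell$ has slope $r_l/4$ on $[l,l+1]$. Indeed, if $t\in[l,l+1]$, then the maps before $P_l$ act as translations by (i), and those after $P_{l+1}$ act as the identity. Thus $\Psi$ is uniform, independently of $j$, as a map from $(Z,\rho/r_j)\times[j,j+m]$ to $(X,\rho/r_j)$. By \eqref{eq:whitney} and \eqref{eq:depth}, either side of \eqref{eq:solid} forces $|s_i-t_i|$ to be bounded. The equivalence now follows from the uniformity just proved, together with \eqref{eq:whitney} and \eqref{eq:depth}.
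\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $f$ be the boundary map of $q$. Let $\Psi$ and $\Psi'$ be the collars given by Proposition \ref{prop:collar} for $D$ and $D'$, with the same $\lambda$. Define
\[
F_0(\Psi(\eta,t))=\Psi'(f(\eta),t),
\]
and extend over the remaining balls by coning. This is a homeomorphism $D^*\to(D')^*$ with boundary map $f$.

We claim that $F_0$ is solid. Let $k_D(x_i,y_i)\to0$. Along subsequences that stay in a compact part of $D$, we have $k_{D'}(F_0(x_i),F_0(y_i))\to0$ by continuity. Along subsequences that tend to the boundary, the same follows from \eqref{eq:solid}, because $f$ is bilipschitz in the metrics $\rho$. The argument for $F_0^{-1}$ is identical. Theorem \ref{thm:TV} now provides $F$. It is at bounded distance from $F_0$, so its boundary map is $f$. \qed

\section{Loops in reflection domains}

In this section we prove that the last condition in Theorem \ref{thm:reflection} is necessary.

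\begin{prop}\label{prop:necessity}
Let $\Sigma\subset\hR^3$ be a topological $2$-sphere through $\infty$, with complementary domains $U$ and $V$. If a bilipschitz involution of $\R^3$ is a reflection in $\Sigma$, then $U$ and $V$ are uniformly simply connected.
\end{prop}

\subsection{Cutting and pasting spheres}
We work in the piecewise linear category. Given a class in $H^2(M;\Z_2)$, call a map $\bS^2\to M$ \emph{odd} if the class does not vanish on it. The first lemma is the classical exchange along double curves.

\begin{lem}\label{lem:exchange}
Suppose that one or two odd spheres are immersed in an orientable $3$-manifold, in general position and without triple points. By a change in an arbitrarily small neighborhood of the double curves, they can be replaced by the same number of disjoint embedded odd spheres.
\end{lem}

\begin{proof}
The double curves are disjoint circles. Each has two preimage circles, since a monodromy that exchanged the two cooriented sheets would reverse orientation. Along a double curve there are two ways to cut and reglue the sheets so that they no longer cross. Neither affects the other double curves.

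Suppose that the two circles lie on one sphere. They divide it into two disks and an annulus. One of the regluings attaches each disk to the opposite end of the annulus, and gives a sphere in the same homology class modulo $2$.

Suppose that they lie on different spheres, $\Delta_1\cup\Delta_2$ and $\Delta_1'\cup\Delta_2'$. The regluings pair $\Delta_1$ with $\Delta_1'$ or with $\Delta_2'$. The two spheres so obtained add up to the odd class of $\Delta_1'\cup\Delta_2'$, so one of them is odd. Its companion is then odd as well, since the total class is unchanged. We remove the double curves one at a time in this way.
\end{proof}

\begin{lem}\label{lem:sorting}
Let $W\subset\R^3$ be open and $y\notin W$. Let $\Gamma$ be a finite polygonal graph, covered by connected subgraphs $\Gamma_1,\dots,\Gamma_m$, each of which has a point joined to $\infty$ by a path outside $W$. Let $\tau_1,\dots,\tau_N\colon\bS^2\to W$ be piecewise linear maps, transverse to $\Gamma$, with odd winding number about $y$. If
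\[
\sum_{j=1}^N\#\tau_j^{-1}(\Gamma_l)<N/2\qquad\text{for every }l,
\]
then some embedded sphere in $W\setminus\Gamma$ encloses $y$ and no point of $\Gamma$.
\end{lem}

\begin{proof}
Parity refers to the winding number about $y$. We first replace each $\tau=\tau_j$ by an embedded odd sphere that meets each edge of $\Gamma$ at most twice as often. We use the tower of double covers from the proof of the loop theorem \cite[Chapter 4]{Hem}. Let $M_0\subset W$ be a regular neighborhood of the image of $\tau$. As long as $M_i$ has a connected double cover, lift $\tau$ to it, and let $M_{i+1}$ be a regular neighborhood of the image of the lift. The tower ends with a manifold $M$ such that $H^1(M;\Z_2)=0$. By duality, the components of $\partial M$ are spheres and generate $H_2(M;\Z_2)$. Hence one of them is odd.

Take the regular neighborhoods in triangulations that contain the preimages of $\Gamma$. Then the preimage of $\Gamma$ in $M$ consists of short arcs, at most one for each point of $\tau^{-1}(\Gamma)$. So our boundary sphere satisfies the required bound. Now descend the tower. After a small perturbation, an embedded sphere projects under a double cover to an immersed sphere without triple points, whose double curves avoid the preimage of $\Gamma$. Lemma \ref{lem:exchange} makes it embedded without changing its intersections with $\Gamma$.

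We thus have $N$ embedded spheres in $W$ that enclose $y$ and meet each $\Gamma_l$ fewer than $N$ times in total. Suppose that $N\ge2$. By Lemma \ref{lem:exchange}, any two of them can be replaced by two disjoint spheres enclosing $y$, with the same totals. The new spheres are nested. If $\Gamma_l$ meets the inner one, then it also meets the outer one, because it is connected and is joined to $\infty$ outside $W$.

Apply this to the first two spheres, then to the outer new sphere and the third one, and so on. We end with $N$ spheres and the same totals, and the last outer sphere meets every $\Gamma_l$ whose total is positive. Discard this sphere. The other $N-1$ spheres meet each $\Gamma_l$ fewer than $N-1$ times. By induction we reach one sphere that misses $\Gamma$. It encloses no $\Gamma_l$, since these are joined to $\infty$ outside $W$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:necessity}}
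By symmetry and Lemma \ref{lem:limits}, it suffices to contract a polygonal loop $\gamma$ in a domain $G\in\Lim(U)$. Let $U_i\to G$ be normalized copies of $U$, and let $V_i,\Sigma_i,g_i$ be the corresponding copies of $V$, $\Sigma$ and the involution. The maps $g_i$ are $L$-bilipschitz and each fixes a unit vector, so we may assume that they converge locally uniformly.

Choose $a>0$ so that $\gamma\cup g_i(\gamma)$ has distance at least $4a$ from $\Sigma_i$ for all large $i$. Then fix a large $i_0$ such that $|g_i-g_{i_0}|<a$ on $\gamma$ for $i\ge i_0$. Approximate a parametrization of $\Sigma_{i_0}$ in $\hR^3$ by a piecewise linear map $\sigma\colon\bS^2\to\R^3$ that is injective on each triangle. For $|v|<a$ and $i\ge i_0$, the translate $\sigma_v=\sigma+v$ misses $\gamma\cup g_i(\gamma)$, and its winding numbers about these two loops have odd sum.

Fix $i\ge i_0$ and drop this index. The constants below do not depend on $i$. Let $\Phi\colon\R^3\to\overline U$ be the folding map, equal to the identity on $\overline U$ and to $g$ on $V$. A point $y\in\gamma$ has the two preimages $y$ and $g(y)$, and $\Phi$ is a local homeomorphism at both. Hence $\Phi\sigma_v$ misses $\gamma$ and has odd winding number about $y$. All these maps take values in one ball $B(0,R)$.

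Let $0<h<a$. In the grid of side length $h$, let $T$ be the union of the closed cubes at distance at most $h$ from $\overline V$. Then $T$ misses $\gamma$, and $\partial T$ is a union of squares in $U$ within distance $3h$ of $\Sigma$. Consider the edges of those squares that meet $B(0,R)$. To each edge attach a segment from one of its end points to a nearest point $z_l$ of $\Sigma$. This gives connected graphs $\Gamma_l$, with union $\Gamma$, such that $\Gamma_l\cup g(\Gamma_l)$ has length at most $4(1+L)h$.

Apply the coarea formula to the projection onto the normal of each triangle of $\sigma$. It shows that the mean of
\[
n_l(v)=\#\sigma_v^{-1}\big(\Gamma_l\cup g(\Gamma_l)\big)
\]
over $|v|<a$ is at most $C(\sigma,a,L)h$. We fix $h$ so that this is less than $1/2$. For almost every $v$, the intersections are finite in number, lie in the interiors of triangles, and avoid the vertices of $\Gamma$ and their $g$-images. By the law of large numbers there are such vectors $v_1,\dots,v_N$ with $\sum_jn_l(v_j)<N/2$ for all $l$.

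The maps $\tau_j=\Phi\sigma_{v_j}$ meet $\Gamma_l$ exactly $n_l(v_j)$ times. They miss $V$ and a neighborhood of each $z_l$. So each $z_l$ can be joined to $\infty$ by a path that they all miss. Let $W$ be $B(0,R)$ with these paths and $\gamma$ removed.

Consider a point of $\tau_j^{-1}(\Gamma)$. Near it, $\sigma_{v_j}$ is a flat disk that meets an arc of $\Gamma$ or $g(\Gamma)$ in a single point. Their local intersection number is $0$ or $\pm1$, and $\Phi$ preserves it up to sign. The complement of a diameter in a ball has infinite cyclic fundamental group. We can therefore redefine $\tau_j$ on a small disk so that it crosses $\Gamma$ there at most once, transversally. After doing so at all these points, we take piecewise linear approximations.

Lemma \ref{lem:sorting} now gives a polyhedral sphere in $B(0,R)$ that encloses $\gamma$ and no point of $\Gamma$. By Alexander's theorem it bounds a ball, so $\gamma$ bounds a singular disk in $B(0,R)\setminus\Gamma$. In general position, the preimage of $\partial T$ consists of circles, each mapped into the interior of one square. Replace the disks bounded by the outermost circles by cones in these squares. Then $\gamma$ contracts in
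\[
\{x\in U_i:\ \delta_{U_i}(x)\ge h,\ |x|\le R+2h\}.
\]
Since $h$ and $R$ do not depend on $i$, this contraction lies in $G$ for large $i$. \qed

\section{Proofs of Theorems \ref{thm:riemann}, \ref{thm:reflection}, \ref{thm:schoenflies} and Corollary \ref{cor:quasisphere}}

\begin{proof}[Proof of Theorem \ref{thm:riemann}]
We may replace the ball by $\bH^n$. A quasiconformal homeomorphism $\bH^n\to D$ is solid. This gives (c) and, by (G2), also (a) and (b). Conversely, (a), (b) and (G3) give a quasi-isometry $\bH^n\to D$. If (c) holds, then Theorem \ref{thm:main} provides a quasiconformal homeomorphism.

Now let $n=3$, and assume (a), (b) and uniform simple connectivity. Every $G\in\Lim(D)$ is simply connected. Since $\bH^3$ is homogeneous, a limit of quasi-isometries shows that $G$ is quasi-isometric to $\bH^3$, so $G$ has one end. Thus $H_2(G)\cong H^1_c(G)=0$, and $G$ is contractible. Lemma \ref{lem:limits} gives (c).
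\end{proof}

We need two more lemmas. A metric space is \emph{linearly locally connected} if there is $C$ such that any two points of a ball $B(x,r)$ lie in a continuum in $B(x,Cr)$, and any two points outside $B(x,Cr)$ lie in a continuum outside $B(x,r)$.

\begin{lem}\label{lem:surface}
Let $\Sigma\subset\hR^3$ be a topological $2$-sphere through $\infty$ whose complementary domains $U$ and $V$ are uniform. Then $\Sigma$ is linearly locally connected, $U$ has uniformly spherical boundary, and every $G\in\Lim(U)$ is a complementary domain of a topological $2$-sphere.
\end{lem}

\begin{proof}
We use the chordal metric. Uniformity is M\"obius invariant, quantitatively, and it implies linear local connectivity \cite{GM}. Hence $\overline U$ and $\overline V$ have this property, with paths as the continua, and with a constant that is the same for all normalized copies.

Let $B$ be a round ball in $\hR^3$, and suppose that two points of $\Sigma$ are joined by a path in $\overline U\cap B$ and by a path in $\overline V\cap B$. The resulting loop bounds a singular disk in $B$. The preimages of $\overline U$ and $\overline V$ are closed sets that cover the disk and contain its two boundary arcs. Their intersection therefore connects the common end points of these arcs. So the two points lie in a continuum in $\Sigma\cap B$. Complements of balls are balls. Thus $\Sigma$ and all its normalized copies are linearly locally connected with one constant, and so are their Hausdorff limits. All these sets have diameter bounded from below, since the normalized copies contain $\infty$ and a unit vector.

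Let $S$ be any $2$-sphere with these two properties, and let $x\in S$ and $r$ be small. Then $S\cap B(x,r)$ lies in a continuum $K\subset S\cap B(x,2Cr)$. The points of $S$ outside $B(x,2C^2r)$ lie in one component $O$ of $S\setminus K$, and $O$ is an open disk. So $S\setminus O$ has a disk neighborhood in $S\cap B(x,3C^2r)$, in which $S\cap B(x,r)$ contracts. Hence such spheres form an equi-$LC^2$ family.

By a theorem of Whyburn \cite{Wh}, a nondegenerate Hausdorff limit of an equi-$LC^1$ sequence of $2$-spheres is a $2$-sphere. This proves the last assertion. It also allows us to apply Lemma \ref{lem:param} to the Hausdorff closure of the family of normalized copies of $\Sigma$. By (G4), $U$ has uniformly spherical boundary.
\end{proof}

\begin{lem}\label{lem:euclid}
Let $D,D'\subsetneq\R^n$ be uniform domains whose boundaries are topological $(n-1)$-spheres through $\infty$. Let $F\colon D\to D'$ be a quasihyperbolically bilipschitz homeomorphism whose boundary map $f$ fixes $\infty$ and is bilipschitz in the Euclidean metric. Then $F$ is locally $L$-bilipschitz in the Euclidean metric for some $L$.
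\end{lem}

\begin{proof}
We must show that $s=\delta_D(x)/\delta_{D'}(F(x))\sim1$ for $x\in D$. By (G2) and (G4), the maps $f_x\colon\partial D_x\to\partial D'_{F(x)}$ induced by $f$ are uniform in the chordal metric. They multiply Euclidean distances by a factor comparable to $s$. Choose $\xi,\eta\in\partial D_x$ with $|\xi|=|\xi-\eta|=1$. The points $\xi,\eta,\infty$ are chordally separated by a fixed amount, and hence so are $f_x(\xi),f_x(\eta),\infty$. Therefore $s\sim|f_x(\xi)-f_x(\eta)|\sim1$.
\end{proof}

We also use the following observation. A continuous map of $\R^n$ that is $L$-Lipschitz on a closed set, and locally $L$-Lipschitz off it, is $L$-Lipschitz. To see this, split a segment at its first and last points in the closed set.

\begin{proof}[Proof of Theorem \ref{thm:reflection}]
Let $U$ and $V$ be the complementary domains. Clearly (2) implies (1).

Assume (1), and let $g$ be the reflection. It is quasisymmetric on $\R^3$. For $x\in U$, take a nearest point $\xi\in\Sigma$ and a point $\eta\in\Sigma$ with $|\eta-\xi|=\delta_U(x)$. Both are fixed, so $\delta_V(g(x))\le|g(x)-\xi|\lesssim\delta_U(x)$. The same argument applies to $g^{-1}$. Theorem \ref{thm:TV}, applied to $g|U$, thus gives a locally $L$-bilipschitz homeomorphism $F\colon U\to V$ that extends continuously by the identity to $\Sigma$. Using $F^{-1}$ on $V$, we obtain a reflection that is a bilipschitz involution. The complementary domains of the fixed sphere of such an involution are uniform by \cite{HY}. They are uniformly simply connected by Proposition \ref{prop:necessity}. This proves (3).

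Assume (3). By Lemma \ref{lem:surface} and Alexander duality, all limit domains of $U$ and $V$ are acyclic. They are simply connected by Lemma \ref{lem:limits}, and hence contractible. So $U$ and $V$ are uniformly contractible. By (G4) and (G3), the identity of $\Sigma$ is the boundary map of a quasi-isometry $U\to V$. By Lemma \ref{lem:surface} and Theorem \ref{thm:main}, it is the boundary map of a quasihyperbolically bilipschitz homeomorphism $F\colon U\to V$. By Lemma \ref{lem:euclid}, the maps $F$ and $F^{-1}$ together form a bilipschitz reflection. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:schoenflies}]
The condition is necessary because quasiconformal maps are solid. Conversely, let $D$ be one of the complementary domains. The complementary domains of a quasisymmetric hyperplane are uniform by \cite{Va}. After precomposition with similarities, the normalized copies of $f$ form a normal family of quasisymmetric embeddings. Hence every $G\in\Lim(D)$ is a complementary domain of a topological $(n-1)$-sphere, and so it is acyclic. As in the previous proof, $D$ is uniformly contractible.

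By (G4), (G3) and Theorem \ref{thm:main}, $f$ is the boundary map of a quasihyperbolically bilipschitz homeomorphism $\bH^n\to D$. Map the lower half-space onto the other domain in the same way. The resulting homeomorphism of $\R^n$ is quasiconformal, since a hyperplane is removable. If $f$ is bilipschitz, then this homeomorphism and its inverse are Lipschitz by Lemma \ref{lem:euclid} and the observation following it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quasisphere}]
A quasisphere has both properties: conjugate the standard reflection by the quasiconformal map, and restrict that map to the round sphere. Conversely, suppose that $\Sigma$ has both properties and that $\infty\in\Sigma$. Then $\Sigma\setminus\{\infty\}$ is the image of a quasisymmetric embedding of $\R^2$. This embedding extends quasiconformally by Theorems \ref{thm:reflection} and \ref{thm:schoenflies}.

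Finally, a sphere with a quasiconformal reflection is linearly locally connected, by Theorem \ref{thm:reflection} and Lemma \ref{lem:surface}. If it is also Ahlfors $2$-regular, then it is quasisymmetrically equivalent to $\bS^2$ by \cite[Theorem 1.1]{BK}.
\end{proof}

\end{document}
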